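\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,geometry,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{\textbf{The Critical Heisenberg State:\\ Conical Singularities and the Calabrese--Cardy Formula}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the leading order of the Calabrese--Cardy formula for the spin-$\frac12$ Heisenberg antiferromagnet. In the ground state of the infinite chain, an interval of $\ell$ sites has von Neumann entropy $(\frac13+o(1))\log\ell$. The R\'enyi entropies of integer index also have the predicted coefficients. In a first part we study the Temperley--Lieb loop model of weight two on spheres glued from rhombi, and obtain the Cardy--Peschel term of each conical singularity with central charge one. The proof combines separating loops at all scales with the free field limit of the six-vertex model in the plane. In a second part the Yang--Baxter equation factors the ground state vector into thin wedges. H\"older's inequality then bounds the R\'enyi entropies on both sides of index one, so that no analytic continuation in the number of replicas is needed.
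\end{abstract}

\tableofcontents

\section{Introduction}

In a unique gapped ground state of a spin chain, the entanglement entropy of an interval is bounded \cite{Has07}. At a conformal critical point it is expected to grow logarithmically, with a coefficient fixed by the central charge. The spin-$\frac12$ Heisenberg antiferromagnet is the standard interacting test of this prediction.

\subsection{The Heisenberg state}

For even $N$ the Hamiltonian
\[
 H_N=\sum_{j\in\Z/N\Z}\mathbf S_j\cdot\mathbf S_{j+1}\qquad\text{on }(\mathbb C^2)^{\otimes N}
\]
has a unique ground vector $\Omega_N$, of zero magnetization \cite{LSM61}. The vector states converge as $N\to\infty$, see \cite{Ryan26} or Proposition~\ref{prop:state} below. Let $\rho_\ell$ be the density matrix of the limit on $\ell$ consecutive sites, and put
\[
 S_1(\ell)=-\Tr\rho_\ell\log\rho_\ell,\qquad
 S_\alpha(\ell)=\frac{\log\Tr\rho_\ell^\alpha}{1-\alpha},\qquad
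 S_\infty(\ell)=-\log\|\rho_\ell\|.
\]

\paragraph{The prediction.}
Conformal field theory gives
\begin{equation}
 S_\alpha(\ell)\sim\frac c6\Bigl(1+\frac1\alpha\Bigr)\log\ell,
 \label{eq:CC}
\end{equation}
with $c=1$ for this chain \cite{HLW94,VLRK03,CC04}. The derivation of Calabrese and Cardy writes $\Tr\rho_\ell^\alpha$, for integer $\alpha$, as the partition function of a branched cover. It replaces the lattice model by a field theory and then continues the answer to $\alpha=1$. Neither step is rigorous, and the asymptotic exponents at the integers do not determine the coefficient at $\alpha=1$.

\paragraph{Earlier results.}
For chains equivalent to free fermions, Jin--Korepin and Keating--Mezzadri obtained the logarithmic law from Toeplitz and related determinants \cite{JK04,KM04}. Logarithmic bounds are also known for droplet states of the ferromagnetic XXZ chain, where the mechanism is different \cite{BW18,ARFS20}. For the antiferromagnet we know of no earlier proof of \eqref{eq:CC} at any index.

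\subsection{Results}

\begin{theorem}[Main result]
\label{thm:main}
As $\ell\to\infty$,
\[
 S_1(\ell)=\Bigl(\frac13+o(1)\Bigr)\log\ell .
\]
Formula \eqref{eq:CC} holds with $c=1$ for every integer $\alpha\ge2$ and for $\alpha=\infty$. For every $\varepsilon>0$ there is $\varepsilon'>0$ such that, for large $\ell$, the eigenvalues of $\rho_\ell$ outside $[\ell^{-1/3-\varepsilon},\ell^{-1/3+\varepsilon}]$ have sum at most $\ell^{-\varepsilon'}$.
\end{theorem}

Thus $\ell^{1/3+o(1)}$ Schmidt vectors are necessary and sufficient to approximate the state across the ends of an interval to a fixed accuracy.

The central charge enters through a result on partition functions. Let $\Sigma$ be a sphere glued from unit rhombi, with total angle $\Theta_v$ at the corner $v$. Cut each rhombus into $n^2$ similar ones, and let $Z(\Sigma_n)$ be the six-vertex partition function of Section~\ref{sec:surfaces}. Put
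\[
 F(\Sigma)=\frac1{12}\sum_v\Bigl(\frac{2\pi}{\Theta_v}-\frac{\Theta_v}{2\pi}\Bigr).
\]

\begin{theorem}[The conical term]
\label{thm:cone}
Let $\Sigma$ and $\Sigma'$ be finite disjoint unions of spheres, glued from the same collection of unit rhombi. As $n\to\infty$ through even integers,
\[
 \log Z(\Sigma_n)-\log Z(\Sigma'_n)=\bigl(F(\Sigma)-F(\Sigma')+o(1)\bigr)\log n .
\]
\end{theorem}

This is the term predicted by Cardy and Peschel \cite{CP88}, with $c=1$. Its analogue for determinants of discrete Laplacians is known, see \cite{IK20}.

The method starts from the treatment of the Temperley--Lieb--Jones chains by Evans \cite{Evans26}. There the ground state is an expectation over critical random-cluster loops, as in \cite{AN94}. Separating loops occur at every scale and screen an insertion from its surroundings, which excludes charged sectors. We use the same screening at loop weight two, in order to cut and reglue surfaces. In an annulus of fixed shape it works only up to a bounded factor, and that is too coarse for the coefficient of the logarithm. We therefore add a mass term, under which a separating circuit occurs with probability close to one. The cost of the mass term is a Gaussian determinant.

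Two theorems are taken as inputs. They are the crossing estimates of Duminil-Copin, Li and Manolescu \cite{DCLM}, and the free field limit in the plane of Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM}. Conformal invariance on the square lattice has since been established \cite{ADHLM1,ADHLM2,OAI26}. Our surfaces have conical points and lines across which the rhombus changes, so we derive the convergence that we need from the two inputs.

Part~\ref{part:one} proves Theorem~\ref{thm:cone}. Section~\ref{sec:loops} sets up the loop model, Section~\ref{sec:mass} treats mass terms, Section~\ref{sec:GFF} identifies the limiting field on a rhombic sphere, and Section~\ref{sec:cone} computes the conical term. Part~\ref{part:two} proves Theorem~\ref{thm:main}. Section~\ref{sec:fans} factors the state, Section~\ref{sec:entropy} computes the entropies, and Section~\ref{sec:overview} records what remains open.

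\part{Rhombic spheres}
\label{part:one}

\section{Heights and loops}
\label{sec:loops}

\subsection{Rhombic surfaces}
\label{sec:surfaces}

A \emph{rhombic sphere} or \emph{rhombic disc} is a surface of that topological type glued from finitely many rhombi of side one. The rhombi, their sides and their corners are the \emph{faces}, \emph{edges} and \emph{nodes}. For even $n$, the subdivision $\Sigma_n$ cuts each face into $n^2$ similar rhombi, the \emph{tiles}. Colour the vertices of the tiles alternately even and odd, with all nodes even. A \emph{site} is a vertex or the centre of a tile, and each centre is adjacent to the four vertices of its tile.

A \emph{height function} is an integer function $h$ on the sites which has the parity of each vertex and differs by at most one on adjacent sites. A tile with angle $\theta$ at its even vertices has weight $\theta/\pi$ if $h$ is even at its centre, and weight $1-\theta/\pi$ otherwise. The weight of $h$ is the product over the tiles, and $Z(\Sigma_n)$ is the total weight of the height functions modulo even constants. Summing over the centres gives the six-vertex model with weights $(\theta/\pi,1-\theta/\pi,1)$.

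In each tile, $h$ is constant on the diagonal whose parity is that of $h$ at the centre. We call this diagonal \emph{open}, and write $\eta$ for the configuration of open diagonals. The even and odd open clusters are separated by disjoint loops. Given $\eta$, the increments of $h$ across the loops are independent fair signs \cite{BKW76}. Each loop thus has weight two. By Euler's formula, the law $\phi$ of the open even diagonals is the random-cluster measure with $q=4$ and $p/(1-p)=2\theta/(\pi-\theta)$. These are the critical isoradial weights of \cite{DCLM}. We use its FKG inequality, domain Markov property and comparison of boundary conditions \cite{Gri06}.

A \emph{row lattice} is a tiling of the plane by horizontal rows of congruent tiles, each with two horizontal sides. The angle of a row is the argument of the other sides, directed upwards. In $\LL(\beta,\beta')$ the rows above the real axis have angle $\beta$ and those below have angle $\beta'$. Away from its nodes, $\Sigma_n$ is locally a piece of such a lattice.

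\begin{theorem}[{\cite[Section~3]{DCLM}, see also \cite[Section~2]{DKKMO}}]
\label{thm:RSW}
Fix $\varepsilon>0$ and an aspect ratio. In a row lattice with angles in $[\varepsilon,\pi-\varepsilon]$, consider an axis-parallel rectangle of that aspect ratio which is large compared with the tiles. It is crossed in the long direction by an open even path with probability bounded below, uniformly in the boundary conditions at a distance equal to its width. The same holds for odd paths.
\end{theorem}

\begin{theorem}[{\cite[Theorem~2.8 and its anisotropic extension]{DKLM}}]
\label{thm:DKLM}
There is $\sigma>0$ with the following property. On $\LL(\beta,\beta)$ with tiles of side $1/n$, and for smooth compactly supported $g$ of mean zero, $\sigma^{-1}\int hg$ converges in law to a centred Gaussian of variance $(g,(-\Delta)^{-1}g)$.
\end{theorem}

The \emph{field} $u$ is the function equal on each tile to $\sigma^{-1}$ times the height of its centre, and $u(g)=\int ug$. Using vertices instead of centres changes $u$ by a bounded local variable of mean zero, which averages out by Lemma~\ref{lem:separating}.

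\subsection{Separating loops}

For a set $A$ of tiles, let $\phi_A$ be $\phi$ conditioned on the even diagonals of $A$ being open.

\begin{lemma}[Separating loops]
\label{lem:separating}
For a rhombic sphere there are $a\in(0,1]$, $C$ and $r_0$ such that the following hold for all $n$, $A$, $z$ and $1/n\le r\le R\le r_0$.
\begin{enumerate}[leftmargin=*]
\item Given $\eta$ outside $B(z,R)\setminus B(z,r)$, an open even circuit separates $B(z,r)$ from the complement of $B(z,R)$ with $\phi_A$-probability at least $1-C(r/R)^a$.
\item Given $\eta$ outside $B(z,R)$, its law in $B(z,r)$ is within $C(r/R)^a$ in total variation of a law determined by the lattice and by $A$ in $B(z,R)$.
\item The number of loops which meet $B(z,r)$ and leave $B(z,2r)$ has a uniform exponential tail.
\end{enumerate}
These statements hold at all scales in pieces of a row lattice with finitely many angles. In addition:
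\begin{enumerate}[leftmargin=*,start=4]
\item Let $A$ lie in a polygonal region $U$, at distance at least $\delta$ from $\partial U$. The probabilities that all even diagonals of $A$ are open, under $\phi$ and under the wired measure of $U$, are comparable with constants depending only on $U$ and $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a dyadic annulus which is centred at a node, or is small compared with its distance from the nodes. By Theorem~\ref{thm:RSW} and the FKG inequality it contains an open even circuit with conditional probability bounded below. All but boundedly many dyadic scales between $r$ and $R$ supply such an annulus, and successive conditioning proves (1). For (2), couple monotonically with the wired measure of $B(z,R)$, revealing from the outside. The two configurations can be made to agree inside the first open even circuit of the smaller one.

For (3), cover the circle of radius $3r/2$ by boundedly many small balls. By (1) and FKG, with probability bounded below no odd cluster crosses the annulus. This remains true for the unexplored part after some crossing odd clusters have been revealed, since these are bounded by open even diagonals. So the number of crossing clusters, and hence of crossing loops, has a geometric tail.

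In (4), one inequality is comparison of boundary conditions. For the other, open even circuits following the components of $\partial U$ exist with probability bounded below. Given these circuits, the measure between them dominates the wired measure, up to a factor four for each component.
\end{proof}

To \emph{pin} a set $A$ of tiles is to require $h=0$ at their centres. We write $\PP_A$ and $Z(A)$ for the resulting law and partition function. We consider three settings, with $n\to\infty$ in each.
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item A fixed rhombic sphere. The pinned set is a nonempty union of a fixed number of lattice parallelograms, converging to nondegenerate parallelograms with union $A$. It eventually contains each compact subset of the interior of $A$. We denote it also by $A$.
\item The plane $\LL(\beta,\beta')$, pinned on and outside a circuit of even diagonals. The circuit stays in a bounded set and has diameter bounded below.
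\item The plane $\LL(\beta,\beta')$ with nothing pinned. We normalize $h$ by $\int hg_0\in[0,2)$, for a fixed smooth probability density $g_0$ of compact support.
\end{enumerate}
In the plane all estimates refer to a fixed bounded region. To keep the graph finite, we replace the plane by the double of a piece containing the disc of radius $n$. By Lemma~\ref{lem:separating} this changes the law of the increments in bounded regions by $o(1)$ in total variation.

Let $\widetilde\PP$ be the law given by $\phi_A$ and independent signs, with $h=0$ on one parallelogram $A'$ in setting (a). Then $\PP_A$ is $\widetilde\PP$ conditioned on the other parallelograms having height zero. This event has probability bounded below, since it occurs when they are joined by open even paths. In (b) and (c), $\widetilde\PP$ is the law itself, and in (b) we put $A'=A$.

Let $\NN(x,y)$ count the loops which separate both $x$ and $y$ from $A'$. In (c), count the loops which surround both points and meet a fixed large disc. Put $\Lambda(x,y)=1+\log_+(1/|x-y|)$. Such loops have diameter at least of order $|x-y|$, and in (a) and (b) they meet the geodesic from $x$ to $A'$. Summing Lemma~\ref{lem:separating}(3) over dyadic diameters, and then using part (1), gives
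\begin{equation}
 \|\NN(x,y)\|_k\le C_k\Lambda(x,y),\qquad
 \widetilde\E\,\NN(x,y)\le C\Lambda(x,y)\Bigl(\frac{\dist(x,A')+1/n}{|x-y|}\Bigr)^{a/2},
 \label{eq:N}
\end{equation}
the second bound being for (a) and (b). In those settings $\widetilde\E\,h(x)h(y)=\widetilde\E\,\NN(x,y)$. Khintchine's inequality now gives, in all three settings,
\begin{equation}
 \|u(g)\|_k^2\le C_k\iint\Lambda(x,y)|g(x)g(y)|\,dx\,dy\le C_k'\|g\|_{L^2}^2 .
 \label{eq:moments}
\end{equation}
So the field has subsequential limits in law, as a process indexed by $g\in L^2$, and its moments converge along them.

\subsection{Monotonicity}

A \emph{sign cluster} is a connected component of the set of sites where $h\ne0$. The next lemma is a version of the absolute value FKG property of \cite{DKMO,LO24}.

\begin{lemma}
\label{lem:FKG}
Multiply the weight of $h$ by positive factors, each depending on the height of one site, and suppose that the total weight is finite.
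\begin{enumerate}[leftmargin=*]
\item The law of $h$ in a region is stochastically increasing in its boundary values.
\item If the factors are even, the law of $|h|$ is positively associated. Given $|h|$, the sign clusters have independent fair signs.
\item In that case the moments $\E\prod_ih(x_i)$ are nonnegative. They decrease, as does $|h|$, when more tiles are pinned or factors decreasing in $|h|$ are added.
\end{enumerate}
\end{lemma}
\begin{proof}
Height functions form a lattice under maximum and minimum, and their weight is a product over sites. This is the FKG lattice condition, and it gives (1). The weight of $|h|$ is the same product times $2^m$, where $m$ is the number of sign clusters. Now $m$ is the number of components of the graph on the odd vertices whose edges are the tiles with nonzero centre. It is a supermodular function of this edge set, which gives (2). Given $|h|$, the mean of $\prod h(x_i)$ is $\prod|h(x_i)|$ times the indicator that each sign cluster contains an even number of the $x_i$. This is nonnegative and increasing in $|h|$, which gives (3).
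\end{proof}

We use the following \emph{exploration}. Reveal the union $\mathcal C$ of the sign clusters that contain the centre of a tile in a given set $A_2$. All sites adjacent to $\mathcal C$ have height zero. So the rest of $h$ has the law obtained by pinning, in addition, $A_2$ and all tiles with a site in $\mathcal C$.

\subsection{Transfer matrices}
\label{sec:transfer}

The \emph{boundary vector} $\psi$ of a tiled disc assigns to each sequence of increments along the boundary the total weight of the height functions with those increments. The double of the disc has partition function $\|\psi\|^2$. A tile with angle $\theta$ at the ends of a path of two sides acts on the two increments by
\[
 1-\frac\theta\pi+\frac\theta\pi E,\qquad E=(|{+-}\rangle+|{-+}\rangle)(\langle{+-}|+\langle{-+}|).
\]
Here $E$ is the Temperley--Lieb generator of weight two, and these matrices satisfy the Yang--Baxter equation. We use two classical consequences \cite{Bax78,Bax82}. The boundary vector is unchanged when a hexagon made of three rhombi is retiled. On a ring of $N$ sides, the transfer matrices $T_\beta$ of rows of angle $\beta$ commute with each other and with $\sum_jE_j$.

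After rotating alternate spins by $\pi$ about the third axis, $\sum_jE_j=N/2-2H_N$. This rotation does not affect entropies and we suppress it. On increments with sum zero, $T_{\pi/2}$ and $\sum_jE_j$ are nonnegative and irreducible, and $T_{\pi/2}$ has positive diagonal. So $\Omega_N$ is the Perron--Frobenius vector of $T_{\pi/2}$ and an eigenvector of every $T_\beta$.

\begin{proposition}[The state as a boundary vector]
\label{prop:state}
Fix a row lattice in which all but finitely many rows consist of squares, and an interval $I$ of $\ell$ sides on a horizontal line. Consider tiled discs which coincide with the part of the lattice below this line, up to a distance from $I$ tending to infinity. The reduced density matrices on $I$ of their normalized boundary vectors converge to $\rho_\ell$.

Moreover, the law of the increments of $h$ in the upper half of $\LL(\beta,\beta')$ does not depend on $\beta'$.
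\end{proposition}
\begin{proof}
Expand the double of the disc in loops, and let $m$ be the number of loops crossing $I$. The entry $(\mathbf s,\mathbf s')$ of the reduced density matrix is the mean of $2^{-m}$ times an indicator. The indicator says that the arcs into which $I$ cuts these loops can be oriented to induce $\mathbf s$ below $I$ and $\mathbf s'$ above it. This bounded variable is determined by $\eta$ inside any open circuit around $I$. By Lemma~\ref{lem:separating}(1) and (2), its mean has a limit which does not depend on the discs.

Now take cylinders of circumference $N$ made of the given rows, followed by many rows of squares and closed at the bottom by a tiled disc. Their normalized boundary vectors tend to $\Omega_N$ as the number of rows grows. Letting $N\to\infty$ identifies the limit as $\rho_\ell$.

For the last assertion, close a cylinder with rows of angles $\beta$ and $\beta'$ in this way at both ends. The part below the axis contributes a multiple of $\Omega_N$ for every $\beta'$. Then let the circumference and the numbers of rows tend to infinity.
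\end{proof}

\section{Mass terms}
\label{sec:mass}

Let $\nu$ be a measure with bounded density and compact support, of total mass at most $C_0$, such that
\begin{equation}
 \nu(B(z,r))\le C_0r^{1/2}\qquad\text{for all }z,r.
 \label{eq:frostman}
\end{equation}
For $j\ge1$ cut each face into $4^j$ similar \emph{cells}. In the plane the faces are the unit rhombi. For $j=0$ take the whole surface as one cell. Let $u_j$ be the $\nu$-average of $u$ on each cell of level $j$, and put
\[
 M=\frac12\int u^2d\nu,\qquad M_j=\frac12\int u_j^2\,d\nu,\qquad V_j=M-M_j,\qquad v_j=\widetilde\E V_j .
\]
We write $\PP^\nu$ for the law reweighted by $e^{-M}$. In setting (c) this includes summing over all even shifts of $h$. The weight $e^{-M}$ is a product over sites, so Lemma~\ref{lem:FKG} applies to it. The weight $e^{-M_j}$ depends on finitely many averages, so it passes to the scaling limit. We first compare the two.

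\subsection{Removing the small scales}

\begin{lemma}
\label{lem:nelson}
Fix $C_0$ and $p<\infty$. The following hold in all three settings, uniformly in $\nu$.
\begin{enumerate}[leftmargin=*]
\item If $Y$ is $M_j$, $M_j-M_i$ or $V_j$, with $i\le j$ and $2^j\le n$, then $\widetilde\E e^{-p(Y-\widetilde\E Y)}\le C$.
\item $\lim_{j\to\infty}\limsup_{n\to\infty}\widetilde\E|e^{-(V_j-v_j)}-1|^p=0$.
\item If two pinned sets agree within a fixed distance of $\supp\nu$, the difference of their constants $v_j$ tends to zero in the same limits.
\end{enumerate}
\end{lemma}
\begin{proof}
We adapt Nelson's argument for Wick powers \cite{Nel66}, with separating loops supplying the independence. Let $i_n=\lfloor\log_2n\rfloor$. Put $X_i=M_{i+1}-M_i$ for $i<i_n$, and $X_{i_n}=V_{i_n}$. Fix $1\le i\le i_n$ and write $r=2^{-i}$. Then $X_i=\sum_QX_Q$ over the cells of level $i$, where $X_Q\ge0$ depends only on the increments of $h$ on $Q$.

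By \eqref{eq:moments} and \eqref{eq:frostman}, the square of the $\nu$-average of $u$ on a cell $Q$ has $L^2$ norm at most $C(1+\log_+(1/\nu(Q)))$. Hence
\[
 \|X_Q\|_2\le Ci\,w_Q,\qquad w_Q=\nu(Q)+r^3,\qquad\sum_Qw_Q\le C,\qquad w_Q\le Cr^{1/2}.
\]
For $i=i_n$ this holds because $u$ has bounded oscillation on $Q$. In particular $\widetilde\E X_i\le Ci$.

Put $b=a/40$. Let $X'_Q=\min(X_Q,r^{-b}w_Q)$ if an open even circuit surrounds $Q$ within distance $r^{19/20}$, and let $X'_Q=0$ otherwise. With $X'=\sum_QX'_Q$, Lemma~\ref{lem:separating}(1) and the $L^2$ bound give
\begin{equation}
 0\le\widetilde\E(X_i-X')\le Ci^2r^b .
 \label{eq:truncate}
\end{equation}
Split the cells into $Cr^{-1/5}$ classes, the cells of a class being at distance at least $3r^{9/10}$ from each other. Given $\eta$, the $X'_Q$ of one class are independent, and the law of each depends only on $\eta$ within distance $r^{19/20}$ of $Q$. By Lemma~\ref{lem:separating}(2), conditioning on $\eta$ beyond distance $r^{9/10}$ changes the mean of $X'_Q$ by at most $Cr^{2b}r^{-b}w_Q$. Apply Hoeffding's lemma successively within each class, and H\"older's inequality between the classes. For $s>0$ this gives
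\[
 \log\widetilde\E e^{-s(X'-\widetilde\E X')}\le Csr^b+Cs^2r^{1/2-1/5-2b}\le Csr^b+Cs^2r^{1/4}.
\]
Taking $s=r^{-b}$ and using \eqref{eq:truncate}, we obtain
\begin{equation}
 \widetilde\PP\bigl(X_i<\widetilde\E X_i-2^{-bi/2}\bigr)\le C\exp(-c\,2^{bi/2}).
 \label{eq:lowertail}
\end{equation}

Each $Y$ in (1) is a sum of some of the nonnegative variables $M_0,X_0,X_1,\dots$. Use positivity for the indices below $m$ and \eqref{eq:lowertail} for the others. Then $Y-\widetilde\E Y\ge-Cm^2$, except with probability $C\exp(-c\,2^{bm/2})$. This proves (1). By \eqref{eq:lowertail} and (1), the negative part of $V_j-v_j$ tends to zero in $L^1$. Since $V_j-v_j$ is centred, it tends to zero in $L^1$, and (2) follows. For (3), Lemma~\ref{lem:separating}(2) shows that for small $r$ the two means of $X'$ differ by at most $Cr^b$. Add \eqref{eq:truncate} and sum over $i\ge j$.
\end{proof}

\begin{corollary}
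\label{cor:massive}
Suppose that $u$ converges in law to a Gaussian free field, on a region containing $\supp\nu$, and modulo constants in setting (c). Then under $\PP^\nu$ it converges, with all moments, to the centred Gaussian field of covariance $(-\Delta+\nu)^{-1}$ with the same boundary conditions. In settings (a) and (b),
\begin{equation}
 \log\E e^{-M}=-v_j+\log\E e^{-M_j}+o(1)\qquad(n\to\infty,\text{ then }j\to\infty).
 \label{eq:cost}
\end{equation}
In those settings, let $\xi$ be constant on the cells of a fixed level. Under the weight $\exp(-\frac12\int(u-\xi)^2d\nu)$ the limit has the same covariance and mean $(-\Delta+\nu)^{-1}(\xi\nu)$, locally uniformly in $\xi$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:nelson} and Jensen's inequality, the normalized weights $e^{-M}$ and $e^{-M_j}$ differ by $o(1)$ in $L^2$, and \eqref{eq:cost} holds. For fixed $j$, the weight $e^{-M_j}$ is a bounded continuous function of finitely many averages of $u$. It adds the form $\int u_j^2d\nu$ to the Dirichlet form of the limit, and these forms increase to $\int u^2d\nu$. If $\xi$ has level $i$, the last weight is $e^{-V_i}\exp(-\frac12\int(u_i-\xi)^2d\nu)$, and the same argument applies.

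In setting (c), summing over shifts replaces $e^{-M_0}$ by a positive periodic function of $u_0$. It remains to see that $\sigma u_0$ modulo $2$ becomes uniform and independent of the increments. Let $k\ne0$ be an integer, let $g$ have mean zero, and put $X=\exp(i\pi k\sigma u_0+iu(g))$. This is a function of the increments. Let $X^{(R)}$ be its horizontal translate by an even number of tiles, of total length about $R$. By Lemma~\ref{lem:separating},
\[
 |\E X|^2=\E\bigl[X\overline{X^{(R)}}\bigr]+O(R^{-a/2})+o(1).
\]
The expectation on the right converges to the characteristic function of a Gaussian with variance of order $\log R$. Hence $\E X\to0$.
\end{proof}

\subsection{A heavy wall separates}

\paragraph{The idea of Lemma~\ref{lem:wall}.}
The limiting field has almost no correlation across a wall of large mass. A sign cluster crossing the wall would create such a correlation, because it can be joined to circuits of nonzero height on both sides. So with high probability the two sides are separated by sites of height zero.

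\begin{lemma}
\label{lem:wall}
In setting (a) or (c), suppose that $u$ converges to the free field. Let $\nu$ be $t$ times area on a closed polygonal region $W$. Let $\KK_1,\KK_2$ be compact sets which avoid $W$ and the nodes, meet $\partial A$ in finitely many points, and are separated by $W$. Then
\[
 \lim_{t\to\infty}\limsup_{n\to\infty}\PP^\nu(\text{a sign cluster meets both }\KK_1\text{ and }\KK_2)=0 .
\]
\end{lemma}
\begin{proof}
Let $z\in\partial A$. The probability that a sign cluster of fixed positive diameter meets $B(z,\varepsilon)$ is at most $C\varepsilon^a$ for large $n$. Indeed, by Lemma~\ref{lem:FKG} we may remove the mass and pin only one parallelogram at $z$. An open even circuit around $z$ then meets this parallelogram and has height zero.

The rest of $\KK_i\setminus A$ is covered by finitely many small discs $U_i$ such that $3U_i$ avoids $A$, $W$ and the nodes. Fix such discs $U_1,U_2$, and let $\mathcal E$ be the event that a sign cluster meets both. Let $\mathcal O_i$ be the event that $2U_i\setminus U_i$ contains a circuit of odd diagonals around $U_i$ on which $h\ne0$. Pinning everything outside $3U_i$ lowers its probability, and it occurs if there is an open odd circuit. So $\PP^\nu(\mathcal O_i)\ge c$, uniformly in $t$. By positive association,
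\[
 \PP^\nu(\mathcal E\cap\mathcal O_1\cap\mathcal O_2)\ge c^2\,\PP^\nu(\mathcal E).
\]

Let $\mathcal E'$ be the event that the outermost such circuits exist and lie in one sign cluster. It contains the intersection above, and is determined by $|h|$ on and outside these circuits. Condition on $h$ there. The two interiors are independent and the circuits have the same sign, say positive. With boundary value one the mean height inside a circuit is one, by the symmetry $h\mapsto2-h$. So by Lemma~\ref{lem:FKG}(1) both conditional means are at least one. The complement of $\mathcal E'$ is determined by $|h|$, so it contributes a nonnegative amount to the two-point function. Hence
\[
 \E^\nu h(x_1)h(x_2)\ge\PP^\nu(\mathcal E')\ge c^2\,\PP^\nu(\mathcal E),\qquad x_i\in U_i .
\]
Average over $x_1$ and $x_2$. By Corollary~\ref{cor:massive}, the left side converges to $\sigma^2$ times an average of the kernel of $(-\Delta+t1_W)^{-1}$. This tends to zero as $t\to\infty$, since $W$ separates $U_1$ from $U_2$.
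\end{proof}

\section{The free field on a rhombic sphere}
\label{sec:GFF}

Call $(\beta,\beta')$ \emph{good} if the conclusion of Theorem~\ref{thm:DKLM} holds on $\LL(\beta,\beta')$. We pass from the plane to pinned domains, and from pinned domains to a local Markov property. This will show that all pairs are good, and will identify the limit on a sphere. We write $G_D$ for the inverse of $-\Delta$ on $D$ with Dirichlet boundary conditions.

\subsection{Pinned domains}

\begin{proposition}
\label{prop:domain}
Let $(\beta,\beta')$ be good. In setting (b), suppose that the interiors $D_n$ of the circuits converge in the Carath\'eodory sense to a domain $D$. Then on compact subsets of $D$ the field converges to the free field of covariance $G_D$.
\end{proposition}
\begin{proof}
Odd moments vanish. By polarization it suffices to treat the even moments of $u(g)$, for bounded $g\ge0$ with compact support in $D$.

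\emph{Lower bound.} Choose a polygonal domain $D'\Subset D$ containing $\supp g$. Surround it within $D$ by a curve $\KK_1$, an annulus $W$ and a curve $\KK_2$, in this order. Take the plane with mass $t$ on $W$, and explore the sign clusters of the exterior of $D_n$. By Lemma~\ref{lem:wall} they avoid $D'$ with probability tending to one as $t\to\infty$. On this event the conditional moments of $u(g)$ are at most its moments in $D_n$, by Lemma~\ref{lem:FKG}(3). The other event is negligible by the Cauchy--Schwarz inequality. The limiting variance in the massive plane is at least $(g,G_{D'}g)$. Letting $D'$ increase to $D$ gives the lower bound.

\emph{Upper bound.} The complement of $D$ may be thin, so we put the mass just inside $D$. Map the unit disc conformally onto $D$. Let $\nu$ be $\lambda$ times the image of normalized area on $\{1-2\varepsilon<|w|<1-\varepsilon\}$. This is a multiple of an average of harmonic measures of simply connected domains. Beurling's estimate gives \eqref{eq:frostman} with $C_0$ independent of $\varepsilon$.

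In $D_n$,
\[
 \E M_j\le C4^j\sup_{x\in\supp\nu}\int\E\,\NN(x,y)\,\nu(dy).
\]
By \eqref{eq:N} and \eqref{eq:frostman}, this tends to zero as $n\to\infty$ and then $\varepsilon\to0$. Together with Lemma~\ref{lem:nelson}(2), it shows that the normalized weight $e^{-M}$ tends to one in $L^2$. So adding this mass in $D_n$ changes the moments of $u(g)$ by $o(1)$. Removing the pinning then increases them. By Corollary~\ref{cor:massive}, the resulting moments converge to those of a Gaussian with variance
\[
 \sup_f\Bigl[2(g,f)-\int_{\mathbb R^2}|\nabla f|^2-\int f^2d\nu\Bigr]
 \le\sup_f\Bigl[2(g,f)-\int_D|\nabla f|^2-\int f^2d\nu\Bigr].
\]
Transport the right side to the unit disc. As $\varepsilon\to0$ it converges to the same expression with a Robin boundary term of strength $\lambda/2\pi$. As $\lambda\to\infty$ this decreases to $(g,G_Dg)$.
\end{proof}

\subsection{The Markov property}

\paragraph{The idea of Proposition~\ref{prop:markov}.}
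Observe the field, with a little noise, on an annulus. Conditioning on the observation produces a heavy wall centred at the observed values. Whatever happens outside, the field lies between two fields with constant boundary values $\pm K$ on random circuits. Both are Gaussian in the limit, and the wall makes them almost equal inside.

\begin{proposition}
\label{prop:markov}
Let $u$ be a subsequential limit in setting (a) or (c), and put $\chi(g)=\E e^{iu(g)}$. Let $B$ be an open disc. Suppose that a neighbourhood of $\overline B$ is a piece of a good lattice and avoids $A$, or $\supp g_0$. Then for all $g$ and all $f\in C_c^\infty(B)$,
\begin{equation}
 \chi(g+\Delta f)=\chi(g)\exp\Bigl((f,g)-\frac12\|\nabla f\|^2\Bigr).
 \label{eq:markov}
\end{equation}
\end{proposition}
\begin{proof}
Take concentric discs $B\Subset B_1\Subset B_2\Subset B_3\Subset B_4$ in that neighbourhood. Let $\nu$ be $t\ge1$ times area on $W=B_1\setminus B$. The proof has three steps.

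\emph{Step 1, circuits.} Let $K$ be even. We claim that $B_4\setminus B_3$ contains a circuit of even diagonals around $B_3$ on which $h\ge-K$, with probability tending to one as $K\to\infty$, uniformly in large $n$. Otherwise, by planar duality, a path of sites with $h<-K$ crosses this annulus. Let $h'$ be the height function obtained by erasing all loops much smaller than the width of the annulus. The path contains a site outside all erased loops, where $h=h'$. The supremum of $|h'|$ is tight, by Lemma~\ref{lem:separating}(3) and the normalization of $h$. This proves the claim. The same holds for circuits with $h\le K$.

\emph{Step 2, the observation.} Let $\PP'$ be the law reweighted by $e^{-V_j}$. By Lemma~\ref{lem:nelson} it is within $o(1)$ of the original law in total variation, as $n\to\infty$ and then $j\to\infty$. On each cell $Q$ of level $j$ with $\nu(Q)>0$, let $\xi$ be $u_j$ plus an independent centred Gaussian of variance $1/\nu(Q)$. Since
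\[
 V_j+\frac12\int(u_j-\xi)^2d\nu=\frac12\int(u-\xi)^2d\nu,
\]
the $\PP'$-law of $h$ given $\xi$ is the original law reweighted by a product over sites.

Let $\mathcal G$ be generated by $\xi$ and by $h$ outside $B_4$. Given $\mathcal G$, reveal the outermost circuit of Step 1 with $h\ge-K$. By Lemma~\ref{lem:FKG}(1), the field inside it dominates the field with boundary value $-K$ and the same reweighting. The circuits with $h\le K$ give a bound from above in the same way.

\emph{Step 3, the limit.} For fixed $j$ and $t$, the observation $\xi$ is tight, and the interiors of the circuits range over a Carath\'eodory compact family. Proposition~\ref{prop:domain} and Corollary~\ref{cor:massive} therefore apply uniformly. The limits of the two comparison fields are Gaussian, with covariance and mean
\[
 G^t_D=(-\Delta_D+t1_W)^{-1},\qquad m=G^t_D(t1_W\xi)\mp\sigma^{-1}K\bigl(1-G^t_D(t1_W)\bigr),
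\]
for domains $B_3\subseteq D\subseteq B_4$. On $B$ the covariance tends to $G_B$ as $t\to\infty$, uniformly in $D$.

Put $m_0=G^t_{B_2}(t1_W\xi)$, which is $\mathcal G$-measurable and harmonic in $B$. Let $P^t$ be the Poisson kernel of $-\Delta+t1_W$ in $B_2$. For $x\in B$ and $y\in W$,
\[
 G^t_D(x,y)-G^t_{B_2}(x,y)=\int_{\partial B_2}G^t_D(x,z)P^t(y,z)\,dz .
\]
A Brownian motion from $x$, killed at rate $t$ in $W$, crosses $W$ with probability at most $Ce^{-c\sqrt t}$. Hence on $B$
\[
 |m-m_0|\le Ce^{-c\sqrt t}(K+tY),\qquad Y=\int_{\partial B_2}\Bigl|\int_W\xi(y)P^t(y,z)\,dy\Bigr|\,dz .
\]
The kernel $P^t$ is bounded on $W\times\partial B_2$. So by \eqref{eq:moments}, $Y$ has bounded mean under the original law, uniformly in $n$, $j$ and $t$.

Take bounded $g_1,\dots,g_k\ge0$ supported in $\overline B$, and apply the two comparisons to bounded increasing Lipschitz functions of the vector $((u-m_0)(g_i))_i$. Let $n$, $j$, $t$ and $K$ tend to infinity in this order. The conditional law of this vector given $\mathcal G$ then converges in probability to the centred Gaussian law of covariance $G_B$. Since $m_0(\Delta f)=0$, this proves \eqref{eq:markov} for bounded $g$ vanishing on $B_4\setminus B$. Shrinking $B_4$ to $B$ and using \eqref{eq:moments} gives the general case.
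\end{proof}

\begin{corollary}
\label{cor:good}
Every pair $(\beta,\beta')$ is good.
\end{corollary}
\begin{proof}
Take a subsequential limit on $\LL(\beta,\beta')$. For $g$ of mean zero put $\mathcal R(g)=\chi(g)\exp\frac12(g,(-\Delta)^{-1}g)$. This does not depend on $g_0$. By Theorem~\ref{thm:DKLM}, Proposition~\ref{prop:markov} and a partition of unity, $\mathcal R(g+\Delta f)=\mathcal R(g)$ for smooth $f$ with compact support off the axis. By Proposition~\ref{prop:state}, $\mathcal R(g)=1$ if $g$ is supported above the axis.

By \eqref{eq:moments} we may assume that $g$ is smooth and supported off the axis. Let $g_-$ be its lower part and $\bar g_-$ the reflection of that part. Write $\bar g_--g_-=\Delta w$, with $w$ smooth, odd under reflection, and $O(1/|z|)$ at infinity. Then $\mathcal R(g+\Delta w)=1$. Let $f$ be $w$ cut off smoothly and symmetrically outside radius $R$ and within distance $\varepsilon$ of the axis. Then $\|\nabla(w-f)\|\to0$ as $\varepsilon\to0$ and $R\to\infty$. It remains to show that $u(\Delta w-\Delta f)\to0$ in $L^2$.

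The outer cutoff produces a function of mean zero and size $O(R^{-3})$ on a disc of radius $2R$. Its contribution is $O(1/R)$, by \eqref{eq:moments} rescaled. The inner cutoff produces an odd function of size $O(1/\varepsilon)$ on a strip of width $2\varepsilon$. Its variance is bounded by a constant times an average, over $z,z'$ in the upper half of the strip, of the expected number of loops separating $z$ from $\bar z$ and $z'$ from $\bar z'$. As in \eqref{eq:N}, this number is at most $C\Lambda(z,z')\min(1,\varepsilon/|z-z'|)^{a/2}$. The average tends to zero with $\varepsilon$. Hence $\mathcal R(g)=1$.
\end{proof}

\begin{theorem}
\label{thm:GFF}
In setting (a), $u$ converges to the free field of covariance $G_{\Sigma\setminus A}$.
\end{theorem}
\begin{proof}
Take a subsequential limit. By Corollary~\ref{cor:good} and a partition of unity, \eqref{eq:markov} holds for every smooth $f$ whose support avoids $A$ and the nodes. Let $g$ be bounded. By Lemma~\ref{lem:FKG}(3), the two-point function is nonnegative and at most its value with a single parallelogram pinned. So \eqref{eq:N} shows that $g'\mapsto\E u(g')u(g)$ is given by a bounded function $m$ which tends to zero at $A$. By \eqref{eq:markov}, $-\Delta m=g$ away from $A$ and the nodes. The nodes are removable singularities, and the maximum principle gives $m=G_{\Sigma\setminus A}g$.

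Consequently $\chi(g)\exp\frac12(g,G_{\Sigma\setminus A}g)$ is continuous for the norm $(g,G_{\Sigma\setminus A}g)^{1/2}$. It is invariant under adding the functions $\Delta f$, which are dense for this norm. So it is identically one.
\end{proof}

\section{The conical term}
\label{sec:cone}

Let $\mu$ be the Brownian loop measure of $\Sigma$ for the generator $\Delta$ \cite{LW04,LeJan}. If $\Delta_A$ is the Dirichlet Laplacian of $\Sigma\setminus A$, the loops of duration at least $s$ which avoid $A$ have mass
\[
 m_s(A)=\int_s^\infty\Tr e^{s'\Delta_A}\,\frac{ds'}{s'} .
\]
The next proposition is a lattice form of the restriction formula of \cite{LSW03} at central charge one.

\begin{proposition}
\label{prop:restriction}
Let $A_0,A_1,A_2$ and their unions be as in setting (a), with $\dist(A_1,A_2)>0$. Then
\[
 \lim_{n\to\infty}\log\frac{Z(A_0)\,Z(A_0\cup A_1\cup A_2)}{Z(A_0\cup A_1)\,Z(A_0\cup A_2)}=\frac12\,\mu(\mathcal L),
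\]
where $\mathcal L$ is the set of loops which avoid $A_0$ and meet both $A_1$ and $A_2$.
\end{proposition}
\begin{proof}
For a function of the pinned set, let $\mathsf d$ denote its alternating sum over these four sets, so that the left side is the limit of $\mathsf d\log Z$. Between $A_1$ and $A_2$ choose polygonal curves $\KK_1$, a region $W$ and curves $\KK_2$, each separating $A_1$ from $A_2$, as in Lemma~\ref{lem:wall} for the pinned set $A_0$. Put mass $t$ on $W$, and write $Z^\nu(A)=Z(A)\,\E_Ae^{-M}$.

First consider the massive model. With $\PP=\PP^\nu_{A_0}$,
\[
 \exp(\mathsf d\log Z^\nu)=\frac{\PP(A_1\text{ is pinned}\mid A_2\text{ is pinned})}{\PP(A_1\text{ is pinned})}.
\]
This is at least one, by positive association. Explore the sign clusters of $A_2$, and let $\mathcal E$ be the event that they reach no tile of $A_1$. On $\mathcal E$ the unexplored field is pinned on a set containing $A_2$. So the conditional probability that $A_1$ is pinned is at least the numerator. The ratio is therefore at most $1/\PP(\mathcal E)$. By Theorem~\ref{thm:GFF} and Lemma~\ref{lem:wall}, $\mathsf d\log Z^\nu\to0$ as $n\to\infty$ and then $t\to\infty$.

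Next we compute the cost of the mass. Let $\Pi_j$ be the projection of $L^2(W)$ onto the functions constant on cells of level $j$, and let $G$ be the compression of $G_{\Sigma\setminus A}$ to $L^2(W)$. By Theorem~\ref{thm:GFF},
\[
 -2\lim_n\log\E_Ae^{-M_j}=\log\det(1+t\Pi_jG\Pi_j)=\log{\det}_2(1+t\Pi_jG\Pi_j)+t\Tr\Pi_jG .
\]
The operator $G$ is Hilbert--Schmidt, so the regularized determinant converges as $j\to\infty$. If $\tau$ is the time a loop spends in $W$, the Feynman--Kac formula gives
\[
 \log{\det}_2(1+tG)=\mu\bigl[1-e^{-t\tau}-t\tau;\ \text{the loop avoids }A\bigr].
\]
The kernel of $\mathsf dG$ is bounded on $W\times W$ and continuous off $A_0$, so $\mathsf d\Tr\Pi_jG$ converges to its integral along the diagonal, which is $\mu[\tau;\mathcal L]$. Also $\mathsf dv_j\to0$ by Lemma~\ref{lem:nelson}(3). With \eqref{eq:cost} we obtain
\[
 \lim_n\mathsf d\log\E e^{-M}=-\frac12\,\mu\bigl[1-e^{-t\tau};\mathcal L\bigr].
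\]
Every loop of $\mathcal L$ crosses $W$, and $\mu(\mathcal L)<\infty$. Letting $t\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
\emph{Step 1, the edges.} An edge has \emph{type} $[\beta,\beta']$ if its neighbourhood is a piece of $\LL(\beta,\beta')$ along the axis. We identify congruent types, so $[\beta,\beta']=[\beta',\beta]=[\pi-\beta,\pi-\beta']$. Take two cylinders of circumference four, with rows of angles $(\beta,\beta,\beta',\beta')$ and $(\beta,\beta',\beta,\beta')$, and close each end by a unit square. The two spheres have the same faces and the same $F$. They have the same partition function, because the transfer matrices commute. Their edges differ by
\[
 4[\beta,\beta]+4[\beta',\beta']-8[\beta,\beta'].
\]
Modulo these relations, eight times the formal sum of the edge types of a surface depends only on its faces. So we may take eight copies of $\Sigma$ and of $\Sigma'$, and add such pairs of spheres to the two sides. After this, $\Sigma$ and $\Sigma'$ have equally many edges of each type.

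\emph{Step 2, the holes.} In each face, pin the central parallelogram of one third of its size, rounded symmetrically to the lattice. Call the union $A_0$. By Lemma~\ref{lem:separating}(4), $Z(A_0)/Z(\Sigma_n)$ is comparable to a product of factors, each depending only on $n$ and one face. It therefore suffices to find the asymptotics of
\[
 D(n)=\log Z_\Sigma(A_0)-\log Z_{\Sigma'}(A_0).
\]

\emph{Step 3, halving the number of subdivisions.} Put $n'=2\lfloor n/4\rfloor$ and $e=4\lfloor n/100\rfloor$. For $m\in\{n,n'\}$, use coordinates $[0,m]^2$ in each face of $\Sigma_m$. The \emph{star} of a node is the union of the squares $[0,e]^2$ at that node, and its neighbourhood is the union of the squares $[0,2e]^2$. The \emph{strip} of an edge and its neighbourhood are given in both adjacent faces by
\[
 [e,m-e]\times[0,e/2]\qquad\text{and}\qquad[3e/4,m-3e/4]\times[0,3e/4].
\]
Fix $s>0$. Put $\mathcal W(A)=\log Z(A)-\frac12m_s(A)$ for $m=n$, and use $m_{4s}$ in place of $m_s$ for $m=n'$.

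Starting from $A_0$, pin the stars one at a time, and then the strips. At each step apply Proposition~\ref{prop:restriction}, with $A_1$ the new set and $A_2$ the complement of its neighbourhood. It says that the change in $\mathcal W$ is the same as if $A_2$ were already pinned, up to an error which vanishes as $n\to\infty$ and then $s\to0$. With $A_2$ pinned, the change depends only on the neighbourhood. For a strip it is determined by $m$ and the type of the edge, so the strips contribute equally to $\Sigma$ and $\Sigma'$. For a star it is the same for $m=n$ and $m=n'$. Indeed the lattice neighbourhoods are identical, and their limits differ by a dilation by two, which multiplies durations by four.

When all stars and strips are pinned, $\mathcal W$ is a sum over the faces, and it is the same for $\Sigma$ and $\Sigma'$. It follows that $\mathcal W_\Sigma(A_0)-\mathcal W_{\Sigma'}(A_0)$ takes the same value at $n$ and $n'$, up to a vanishing error. That is,
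\[
 D(n)-D(n')=\frac12\int_s^{4s}\bigl(\Tr_\Sigma e^{s'\Delta_{A_0}}-\Tr_{\Sigma'}e^{s'\Delta_{A_0}}\bigr)\frac{ds'}{s'}+o(1).
\]
On a closed flat surface with conical points, the Friedrichs Laplacian satisfies
\[
 \Tr e^{s\Delta}=\frac{\operatorname{area}(\Sigma)}{4\pi s}+F(\Sigma)+o(1)\qquad(s\to0),
\]
see \cite{Che83} and \cite[Theorem~1]{Kok09}. The holes change the traces of $\Sigma$ and $\Sigma'$ by the same amount up to exponentially small terms, since a short loop meeting a hole stays in its face. Hence $D(n)-D(n')\to(F(\Sigma)-F(\Sigma'))\log2$. Iterating $n\mapsto n'$ proves the theorem.
\end{proof}

\part{Entanglement of an interval}
\label{part:two}

\section{A tiling with two fans}
\label{sec:fans}

By Proposition~\ref{prop:state} and the Yang--Baxter equation, many tilings of the lower half-plane produce the Heisenberg state. We choose one which can be cut into thin wedges at both ends of the interval. The wedges play the part of Baxter's corner transfer matrices \cite{Bax82}, which were used for the entanglement of gapped chains in \cite{PKL99}. The cuts must turn gradually, since each corner will create a conical point.

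Fix integers $k\ge1$ and $r\ge3$, and put $J=2kr$. A word in the letters $1,\dots,J-1$ defines a descending path, the letter $d$ being the unit step $\exp(-i\pi d/J)$. A \emph{swap} replaces adjacent letters $d\,d'$ with $d>d'$ by $d'\,d$. It moves the path to the right across one rhombus. The mirror image $\overline L$ of a word $L$ is obtained by replacing each $d$ by $J-d$.

For $0\le j<k$ put $d_j=J/2+jr$ and
\[
 L_j=\bigl(d_j,d_j+1,\dots,J-2\bigr)\,(J-1)^{2+j}\,\bigl(J-2,J-3,\dots,d_j\bigr)\,\bigl((d_j-1)^2,\dots,2^2\bigr)\,1^{2+j},
\]
where exponents denote repetition. The letters $1$ and $J-1$ occur $2+j$ times, and all others twice. So $L_j$ and $\overline L_j$ have the same letters. Let $L_j^*$ be $L_j$ followed by $k-1-j$ copies of the pair $(J-1)\,1$. All the $L_j^*$ have the same letters.

\begin{lemma}
\label{lem:words}
There is a sequence of swaps passing through $L^*_{k-1},\dots,L^*_0,\overline{L^*_0},\dots,\overline{L^*_{k-1}}$ in this order. Drawn from the same point, the paths $L_j$ and $L_{j-1}$ meet only there.
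\end{lemma}
\begin{proof}
In $L_j$, move the last letter $J-1$ towards the end until a single letter $1$ follows it. Then move one copy of each of $d_j-1,d_j-2,\dots,d_{j-1}$, in this order, to the front. These moves are swaps, and they give $L_{j-1}\,(J-1)\,1$. Every vertex of $L_j$ other than the first and the last two has been displaced, so it lies strictly to the left of the new path. The last two lie below the end of $L_{j-1}$.

In $L_0$, keep the first letter $J/2$. The letters less than $J/2$ stand at the end in decreasing order. Swaps can bring them directly behind the first letter, in any order. Further swaps put the second letter $J/2$ next and sort the remaining letters increasingly. This gives $\overline{L_0}$, and swapping the pairs $(J-1)\,1$ gives $\overline{L_0^*}$. The rest of the sequence is the mirror image of its first part, reversed.
\end{proof}

We now tile a disc $\mathcal D^R$ in the lower half-plane. From the point $0$, lay down the rhombi swept by the swaps from $L^*_{k-1}$ to $L^*_0$. Translate $L^*_0$ from $0$ to $1$, which sweeps a \emph{column} of rhombi with horizontal sides. From the point $1$, lay down the rhombi swept from $L^*_0$ to $\overline{L^*_{k-1}}$. Finally add $R$ columns on each side, and $R$ rows of squares below. The boundary of $\mathcal D^R$ contains $[-R,R+1]$.

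In the subdivision $\mathcal D^R_n$, the interval $[0,1]$ carries $n$ spins. Regard the boundary vector as a matrix $\Psi$, with rows indexed by the increments on $[0,1]$ and columns by the other increments.

\begin{lemma}
\label{lem:Psi}
As $R\to\infty$, $\Psi\Psi^*/\Tr\Psi\Psi^*$ converges to $\rho_n$.
\end{lemma}
\begin{proof}
A swept rhombus and the two adjacent rhombi of a column on its right form a hexagon. Retiling it moves the swept rhombus through the column. In this way all swept rhombi can be moved to the far right without changing the boundary vector. Within a distance of order $R$ from $[0,1]$, the new disc is a piece of a fixed row lattice. Now apply Proposition~\ref{prop:state}.
\end{proof}

The \emph{cut} $c_j$ follows $L_j$ from $0$, then one horizontal edge of the central column, and then $\overline{L_j}$ backwards up to $1$. This is a path of edges, because $L_j$ has the same letters as a prefix of $L_0^*$. By Lemma~\ref{lem:words}, the cuts $c_0,\dots,c_{k-1}$ are nested and meet only at $0$ and $1$. They divide $\mathcal D^R$ into discs $\mathcal P_0,\dots,\mathcal P_k$, where $\mathcal P_0$ is adjacent to $[0,1]$ and only $\mathcal P_k$ depends on $R$. We record two properties.
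\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item At both $0$ and $1$, the disc $\mathcal P_0$ has angle $\pi/2$, and each of $\mathcal P_1,\dots,\mathcal P_k$ has angle $\pi/2k$.
\item Each cut has at most $4J$ corners, and turns by $\pm\pi/J$ at each of them.
\end{enumerate}
The boundary vector of $\mathcal P_j$ is a real matrix $\Psi_j$ between the increments on its two arcs from $0$ to $1$, and
\begin{equation}
 \Psi=\Psi_0\Psi_1\cdots\Psi_k .
 \label{eq:factor}
\end{equation}

\section{H\"older's inequality and the entropy}
\label{sec:entropy}

For even $p$, the Schatten norm satisfies $\|\Psi_j\|_p^p=\Tr(\Psi_j\Psi_j^*)^{p/2}$. This is the partition function of the sphere $\Sigma^{j,p}$ obtained by gluing $p$ copies of $\mathcal P_j$ cyclically, each reflected onto the next along the two arcs in turn. Likewise $\|\Psi\|_2^2$ is the partition function of the double of $\mathcal D^R$.

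\begin{lemma}
\label{lem:ends}
For even $p$, the ratios $\|\Psi_k\|_p/\|\Psi\|_2$ and $\|\Psi\|_p/\|\Psi\|_2$ are comparable to their values at $R=3$, uniformly in $R\ge3$ and $n$.
\end{lemma}
\begin{proof}
The band $\mathcal D^2\setminus\mathcal D^1$ and its mirror image form an annulus, and we call the part of the double beyond it an \emph{end}. The double has one end, and the spheres in the two numerators have $p/2$ ends. When the annulus is pinned, the partition function factors into a term for the end and a term for the rest. By Lemma~\ref{lem:separating}(4), pinning the annulus multiplies the partition function by the same factor in all these spheres, up to constants. So replacing an end of size $R$ by one of size $3$ has the same effect in all of them, up to constants. These effects cancel in the ratios.
\end{proof}

By the Gauss--Bonnet formula, $\sum_v(2\pi-\Theta_v)=4\pi$ on a sphere. Hence
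\begin{equation}
 F(\Sigma)=\frac13+\sum_v\Gamma\Bigl(\frac{\Theta_v}{2\pi}\Bigr),\qquad\Gamma(x)=\frac{(1-x)^2}{12x}.
 \label{eq:Gamma}
\end{equation}
Let $\frac13+\Gamma_0$ be the value of $F$ for the double of $\mathcal D^3$.

\begin{proposition}[R\'enyi indices near one]
\label{prop:near}
Let $x=1\pm1/(2k)$ and $\alpha=2x/(1+x)$. Then, along even $n$,
\[
 \limsup_{n\to\infty}\frac{S_\alpha(n)}{\log n}\le\frac16\Bigl(1+\frac1x\Bigr)\quad\text{if }x<1,\qquad
 \liminf_{n\to\infty}\frac{S_\alpha(n)}{\log n}\ge\frac16\Bigl(1+\frac1x\Bigr)\quad\text{if }x>1.
\]
\end{proposition}
\begin{proof}
The number $p=4kx=4k\pm2$ is an even integer, and
\[
 \frac1{2\alpha}=\frac14+\frac kp=\frac12+\delta,\qquad\delta=\frac{1-x}{4x}.
\]
By Lemma~\ref{lem:Psi}, $\delta S_\alpha(n)$ is the limit of $\log(\|\Psi\|_{2\alpha}/\|\Psi\|_2)$ as $R\to\infty$. Apply H\"older's inequality for Schatten norms to \eqref{eq:factor}, and then Lemma~\ref{lem:ends}. With $R=3$ on the right,
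\begin{equation}
 \delta S_\alpha(n)\le\log\|\Psi_0\|_4+\sum_{j=1}^k\log\|\Psi_j\|_p-\log\|\Psi\|_2+O(1).
 \label{eq:holder}
\end{equation}

Let $\Sigma$ consist of $p$ copies of $\Sigma^{0,4}$ and four copies of each $\Sigma^{j,p}$ with $1\le j\le k$. Let $\Sigma'$ consist of $2p$ copies of the double of $\mathcal D^3$. Every face of $\mathcal D^3$ occurs $4p$ times in each. The right side of \eqref{eq:holder} is $(4p)^{-1}\log(Z(\Sigma_n)/Z(\Sigma'_n))+O(1)$, so Theorem~\ref{thm:cone} applies.

By (i), the total angle at $0$ and at $1$ is $2\pi$ in $\Sigma^{0,4}$, and $2\pi x$ in $\Sigma^{j,p}$ for $j\ge1$. By (ii), each corner of a cut gives nodes of angle $2\pi(1\pm1/J)$, for which $\Gamma=O(J^{-2})$. The nodes on the rest of $\partial\mathcal D^3$ contribute $\frac p2\Gamma_0$ to $\Sigma^{k,p}$. All other nodes are flat. So \eqref{eq:Gamma} gives, with constants depending on $k$,
\[
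 F(\Sigma^{0,4})=\frac13+O(1/J),\qquad
 F(\Sigma^{j,p})=\frac13+2\Gamma(x)+\frac p2\,\Gamma_0\mathbf 1_{j=k}+O(1/J).
\]
The terms $\Gamma_0$ cancel in \eqref{eq:holder}, and we obtain
\[
 \limsup_{n\to\infty}\frac{\delta S_\alpha(n)}{\log n}
 \le\frac\delta3+\frac{2k}p\,\Gamma(x)+O(1/J)
 =\frac\delta6\Bigl(1+\frac1x\Bigr)+O(1/J).
\]
The left side does not depend on $J$. Let $J\to\infty$ and divide by $\delta$, which has the sign of $1-x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\alpha\ne1$ the difference $S_\alpha(\ell+1)-S_\alpha(\ell)$ is bounded. This follows from $\rho_{\ell+1}\le2\rho_\ell\otimes1$ and the same inequality on the complement in a purification. So Proposition~\ref{prop:near} holds along all integers. The entropy $S_\alpha$ is decreasing in $\alpha$. For every $k$ we therefore have
\[
 \frac16\Bigl(1+\frac{2k}{2k+1}\Bigr)\le\liminf_{\ell\to\infty}\frac{S_1(\ell)}{\log\ell}
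 \le\limsup_{\ell\to\infty}\frac{S_1(\ell)}{\log\ell}\le\frac16\Bigl(1+\frac{2k}{2k-1}\Bigr).
\]
Letting $k\to\infty$ gives the first assertion.

For $\alpha<1$, the eigenvalues below $\ell^{-1/3-\varepsilon}$ have sum at most
\[
 \ell^{-(1-\alpha)(1/3+\varepsilon)}\Tr\rho_\ell^\alpha
 =\exp\Bigl((1-\alpha)\bigl(S_\alpha(\ell)-(\tfrac13+\varepsilon)\log\ell\bigr)\Bigr).
\]
By Proposition~\ref{prop:near} with $k$ large, this is at most a negative power of $\ell$. The eigenvalues above $\ell^{-1/3+\varepsilon}$ are treated in the same way with $\alpha>1$.

Finally let $\alpha\ge2$ be an integer. Then $\|\Psi\|_{2\alpha}^{2\alpha}$ is the partition function of the $\alpha$-fold cover of the double, branched at $0$ and $1$. For $R=3$ this sphere has $F=\frac13+2\Gamma(\alpha)+\alpha\Gamma_0$. By Lemmas~\ref{lem:Psi} and~\ref{lem:ends} and Theorem~\ref{thm:cone},
\[
 \lim_{n\to\infty}\frac{\log\Tr\rho_n^\alpha}{\log n}=\frac{1-\alpha}3+2\Gamma(\alpha)=\frac16\Bigl(\frac1\alpha-\alpha\Bigr).
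\]
This is \eqref{eq:CC} with $c=1$. The case $\alpha=\infty$ follows from $(1-1/\alpha)S_\alpha\le S_\infty\le S_\alpha$.
\end{proof}

\section{Overview}
\label{sec:overview}

The coefficient $\frac13$ in Theorem~\ref{thm:main} is the constant in \eqref{eq:Gamma}, which comes from the Euler characteristic of the sphere. The conical points contribute only at second order in $\alpha-1$. The value of $\sigma$ is never used, in agreement with the prediction that the coefficient does not depend on the Luttinger parameter.

Theorem~\ref{thm:main} gives the leading order only. The predicted constant term remains open, as does the exact coefficient at noninteger R\'enyi indices. The obstacle to the latter is the disc $\mathcal P_0$, whose right angles produce only cones with angles in $\pi\mathbb N$.

The argument of Part~\ref{part:two} is largely geometric, and we expect it to apply to other solvable chains. Part~\ref{part:one} uses the independent signs of the loops, which are special to loop weight two. Its extension is open for the XXZ chains in the critical range, and for the Temperley--Lieb--Jones states of \cite{Evans26}, where the expected central charges are those of the unitary minimal models.

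\end{document}
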